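\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{enumitem}
\setlist[itemize]{noitemsep, topsep=0pt}
\setlist[enumerate]{noitemsep, topsep=0pt, label=\textup{(\roman*)}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\edet}{e^{\rm det}_{d,\alpha,\gamma}}
\newcommand{\eran}{e^{\rm ran}_{d,\alpha,\gamma}}
\DeclareMathOperator{\median}{med}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}

\title[A closed formula for lattice rules]{A closed formula for near-optimal lattice rules in every dimension}
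\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
We give a closed formula for the generating vector of a rank-1 lattice rule
with error $N^{-\alpha+o(1)}$ in all Korobov classes. It works for every
smoothness $\alpha$, every dimension and every power of two $N$.
The proof is elementary and all constants are effective.
A second formula gives the optimal rates independently of the dimension,
for almost all primes in the deterministic setting
and with random primes in the randomized setting.
\end{abstract}

\maketitle

Rank-1 lattice rules are among the simplest methods for integrating a function
$f\colon[0,1]^d\to\C$ of many variables, see \cite{DKP22,Nie92,Nuy26} for introductions.
The rule with $N$ points and generating vector $z\in\Z^d$ is
\[
 Q_N^z(f)\,:=\,\frac1N\sum_{i=0}^{N-1} f\left(\frac{iz \bmod N}{N}\right).
\]
Its classical figure of merit is the Zaremba index
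\[
 \rho(N,z)\,:=\,\min_{\substack{h\in\Z^d\setminus\{0\}\\ h\cdot z\equiv_N 0}}\Pi(h),
 \qquad\text{where}\quad \Pi(h):=\prod_{j=1}^d\max(1,|h_j|)
\]
and $\equiv_N$ stands for congruence modulo $N$.
The index is at most $N$, and the rule is good if the index is close to $N$.

Good generating vectors are known to exist since the work of Korobov \cite{Kor59},
Bakhvalov \cite{Bah59} and Hlawka \cite{Hla62}.
In dimension two, the Fibonacci numbers provide a formula for them.
For $d\ge3$, the existence proofs rest on averaging,
and it is a long-standing problem to write a good vector down.
Generating vectors are therefore found by a computer search \cite{EKNO21,Kuo03,NC06,SR02},
or they are drawn at random, as in the universal median algorithms
of Goda and L'Ecuyer \cite{GL22} and of Goda and Krieg \cite{GK25}.
We show that the optimal rate can be reached with neither a search nor randomness.

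\begin{samepage}
\begin{algorithm}\label{alg:power}
Let $N\ge2$ and $d\in\N$.
\begin{enumerate}
\item Put $m=\big\lceil\sqrt{\log_2N}\,\big\rceil$ and $a=(2^m+1)^m$.
\item Use the lattice rule $Q_N^z$ with $z=(1,a,a^2,\ldots,a^{d-1})$.
\end{enumerate}
\end{algorithm}
\end{samepage}

The multiplier $a$ depends only on $N$.
Its choice and its analysis draw on several older ideas:
\begin{itemize}
\item Vectors of the form $(1,a,\ldots,a^{d-1})$ go back to Korobov \cite{Kor60},
who determined $a$ by a search.
\item The entries of $z$ are values of binomial functions $(1+x)^\omega$.
The Hermite--Pad\'e approximations of these functions were studied by Mahler \cite{Mah31,Mah68},
and Beukers \cite{Beu81} used Pad\'e approximations with a large integer exponent $\omega$.
Lemma~\ref{lem:digits} is a discrete way of writing such approximations.
\item Lower bounds for linear forms in terms of the product of their coefficients
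are known in Diophantine approximation as Baker-type estimates, see \cite{Bak64,Bak65,VZ05}.
\item As in Niven's proof that $\pi$ is irrational \cite{Niv47},
we construct an integer of absolute value less than one,
which cannot vanish because all contributions to it have the same sign.
\end{itemize}

What is new is the formula, together with a short argument
that treats all sizes and all signs of the entries of $h$ at once.
In the following theorem, $\edet$ is the worst-case error on the Korobov class
with smoothness $\alpha$ and weights $\gamma$, see Section~\ref{sec:preliminaries}.
No method with $N$ function values has a worst-case error of smaller order than $N^{-\alpha}$,
even for $d=1$.

\begin{theorem}\label{thm:main}
For every $d\in\N$, the vector $z$ from Algorithm~\ref{alg:power} satisfies the following.
\begin{enumerate}
\item If $N$ is any power of two, then
\[
 \rho(N,z)\,\ge\,N\cdot(5d)^{-3d\lceil\sqrt{\log_2N}\,\rceil}.
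\]
\item If $N$ is any power of two, then for all $\alpha>1/2$ and all weights $0<\gamma_u\le1$,
\[
 \edet(Q_N^z)\,\le\,N^{-\alpha}\,\exp\Big(C_\alpha\, d\,\log(5d)\,\sqrt{\log N}\Big),
\]
with a computable constant $C_\alpha$.
In particular, the error is at most $CN^{-\alpha+\varepsilon}$ for every $\varepsilon>0$.
The constant $C$ does not depend on $d$ for product weights with
$\gamma_j=O(\exp(-cj^\beta))$, where $c>0$ and $\beta>1$.
\item For all primes $N$ outside a set of relative density zero,
we have $\rho(N,z)\ge N/(\log N)^{d+1}$.
\end{enumerate}
\end{theorem}

Part~(ii) gives the error $N^{-\alpha+o(1)}$ as long as $d\log(5d)=o(\sqrt{\log N})$.
For arbitrary dimensions and polynomially decaying weights, we use a second formula.
Let $\mathcal P_n$ be the set of primes in $(n/2,n]$.

\begin{samepage}
\begin{algorithm}\label{alg:inverse}
Let $n\ge4$ and $d\in\N$. Put $\ell=\lceil\log_2n\rceil$, $B=\ell^{\,\ell}$
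and $L=2\lceil\log_2B\rceil+1$.
\begin{enumerate}
\item For $p\in\mathcal P_n$, let $w(p)$ be the vector with entries
\[
 w_j(p)\,=\,(B+j)^{p-2}\bmod p .
\]
\item Draw $p_1,\ldots,p_L$ independently and uniformly from $\mathcal P_n$ and return
\[
 M_n(f)\,:=\,\median\big\{Q_{p_i}^{w(p_i)}(f)\ :\ 1\le i\le L\big\}.
\]
\end{enumerate}
\end{algorithm}
\end{samepage}

Thus $w_j(p)$ is the inverse of $B+j$ modulo $p$ whenever this inverse exists.
The median acts on real and imaginary parts separately,
and $M_n$ needs $O(n\log n\log\log n)$ function values.
It is the algorithm of \cite{GK25} with a formula in place of the random vectors.
The use of a random number of points goes back to \cite{Bah61,KKNU19}.
We write $\eran$ for the randomized error.

\begin{theorem}\label{thm:primes}
For each $n\ge4$ there is a set $\mathcal G_n\subseteq\mathcal P_n$, depending only on $n$,
with $|\mathcal G_n|\ge(1-e^{-(\log n)^{2/3}})\,|\mathcal P_n|$, such that the following holds.
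Let $\alpha>1/2$, $\varepsilon>0$, and let $\gamma$ be product weights with $\gamma_j=O(j^{-\alpha})$.
Then, with a constant $C$ that depends neither on $d$ nor on $n$,
\begin{enumerate}
\item $\edet(Q_p^{w(p)})\le C\,n^{-\alpha+\varepsilon}$ for all $p\in\mathcal G_n$, and
\item $\eran(M_n)\le C\,n^{-\alpha-1/2+\varepsilon}$.
\end{enumerate}
\end{theorem}

Every non-increasing sequence $\gamma\in\ell_{1/\alpha}$ satisfies $\gamma_j=O(j^{-\alpha})$.
For ordered weights, we therefore obtain both rates of \cite{GK25} under the assumption made there.
Kuo, Nuyens and Wilkes \cite{KNW23} reach the randomized rate with a fixed vector and without a median,
but their vector comes from a search that depends on $\alpha$ and $\gamma$.
Bounds for general weights are given in
Theorems~\ref{thm:power-detailed}, \ref{thm:primes-det} and~\ref{thm:primes-ran}.

\begin{remark}[Earlier explicit constructions]
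To our knowledge, the best formulas in the literature on lattice rules for $d\ge3$
are those of Hua and Wang \cite{HW81}. They use units of number fields and give the rate
$\alpha\big(\frac12+\frac1{2(d-1)}\big)$ instead of $\alpha$.
The explicit lattices of Sakai and Goda \cite{SG26} aim at a different property, namely quasi-uniformity.
Frolov's rule \cite{Fro76} is explicit and optimal, but it is not of the form $Q_N^z$.

There is also an ineffective route, which we have not seen stated for lattice rules.
Let $\theta_1,\ldots,\theta_d$ be algebraic $2$-adic integers that are linearly independent over $\Q$.
A standard consequence of the $p$-adic subspace theorem \cite{Sch77} is that
$|h\cdot\theta|_2\ge c\,\Pi(h)^{-1-\varepsilon}$ for all $h\ne0$.
Hence $\theta\bmod N$ has index at least $c'N^{1-\varepsilon}$ if $N$ is a power of two.
No method is known to compute $c'$, so this gives no bound for any given $N$
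and no control of the dependence on $d$.
\end{remark}

\begin{remark}[Discrepancy]
The discrepancy of the nodes of $Q_N^z$ is $O_d((\log N)^d/\rho(N,z))$, see \cite[Section~5.1]{Nie92}.
For powers of two, Algorithm~\ref{alg:power} thus gives lattice point sets with discrepancy
$N^{-1}\exp(O_d(\sqrt{\log N}))$.
\end{remark}

\begin{remark}[Limitations]
For powers of two, we lose a factor $\exp(O_d(\sqrt{\log N}))$,
whereas averaging loses only a power of $\log N$.
The bounds in Theorem~\ref{thm:main} are informative only for very large $N$,
and we make no claim about the performance for small $N$.
The exceptional primes in Theorem~\ref{thm:main}(iii) and Theorem~\ref{thm:primes}
are counted but not identified.
It remains open to find a formula that is provably dimension-independent
for polynomially decaying weights along an explicit sequence of moduli.
\end{remark}

\section{Preliminaries}\label{sec:preliminaries}

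We follow the notation of \cite{GK25}.
Let $\alpha>1/2$, and let $0<\gamma_u\le1$ for finite sets $u\subset\N$, with $\gamma_\emptyset=1$.
Product weights are those of the form $\gamma_u=\prod_{j\in u}\gamma_j$.
For $h\in\Z^d$, put $\supp(h)=\{j:h_j\ne0\}$ and
\[
 r_{d,\alpha,\gamma}(h)\,=\,\gamma_{\supp(h)}^{-1}\,\Pi(h)^\alpha .
\]
The Korobov class $\mathcal H_{d,\alpha,\gamma}$ consists of the continuous one-periodic functions $f$
whose Fourier coefficients satisfy
\[
 \|f\|_{d,\alpha,\gamma}^2\,:=\,\sum_{h\in\Z^d}r_{d,\alpha,\gamma}(h)^2\,|\hat f(h)|^2\,<\,\infty.
\]
Their Fourier series converge absolutely.
Let $I_d(f)$ be the integral of $f$ over $[0,1]^d$.
The errors of a deterministic rule $Q$ and of a randomized algorithm $M$ are
\begin{align*}
 \edet(Q)&\,:=\,\sup_{\|f\|_{d,\alpha,\gamma}\le1}|I_d(f)-Q(f)|,\\
 \eran(M)&\,:=\,\sup_{\|f\|_{d,\alpha,\gamma}\le1}\E\,|I_d(f)-M(f)|.
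\end{align*}

We call $h$ a \emph{dual vector} of $Q_N^z$ if $h\in\Z^d\setminus\{0\}$ and $h\cdot z\equiv_N0$.
Summing a geometric series and applying the Cauchy--Schwarz inequality gives the familiar identities
\begin{equation}\label{eq:error}
 Q_N^z(f)-I_d(f)=\sum_{h\text{ dual}}\hat f(h),
 \qquad
 \edet(Q_N^z)^2=\sum_{h\text{ dual}}\frac1{r_{d,\alpha,\gamma}(h)^2},
\end{equation}
see \cite[Proposition~1.12 and Theorem~2.19]{DKP22}.

For $\emptyset\ne u\subseteq\{1,\ldots,d\}$, let $\rho_u$ be the minimum of $\Pi(h)$
over the dual vectors with $\supp(h)\subseteq u$.
These numbers control the error. The argument is classical, compare \cite{Bah59,Nie92},
and we include it because we need the dependence on $u$.

\begin{lemma}\label{lem:index-error}
Let $1/2\le\lambda<\alpha$ and $C_{\alpha,\lambda}=2^{2\lambda+1}/(1-4^{\lambda-\alpha})$.
Every lattice rule satisfies
\[
 \edet(Q_N^z)^2\,\le\sum_{\emptyset\ne u\subseteq\{1,\ldots,d\}}
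 \gamma_u^2\,C_{\alpha,\lambda}^{|u|}\,\rho_u^{-2\lambda}.
\]
\end{lemma}

\begin{proof}
Fix $u$, put $k=|u|$, and choose $\tau\in\N_0$ with $2^\tau\le\rho_u<2^{\tau+1}$.
For $s\in\N_0^u$, write $|s|=\sum_js_j$, and let $A_s$ be the set of dual vectors with support $u$
and $2^{s_j}\le|h_j|<2^{s_j+1}$ for all $j\in u$.
If $A_s$ is not empty, then $2^{|s|+k}>\rho_u$.

The set $A_s$ lies in a union of $2^k$ boxes with $2^{s_j}$ consecutive integers in direction $j$.
By repeated halving, we split each of them into $2^{\max(0,|s|-\tau)}$ boxes
with at most $2^\tau$ integer points.
The difference $h$ of two distinct points of such a box has $\Pi(h)<2^\tau\le\rho_u$.
So the box contains at most one dual vector, and a non-empty set $A_s$ satisfies
\[
 |A_s|\,\le\,2^k\max\Big(1,\frac{2^{|s|+1}}{\rho_u}\Big)
 \,\le\,2^k\Big(\frac{2^{|s|+k}}{\rho_u}\Big)^{2\lambda}.
\]
It follows that
\[
 \sum_{\substack{h\text{ dual}\\ \supp(h)=u}}\Pi(h)^{-2\alpha}
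 \,\le\,\frac{2^{(2\lambda+1)k}}{\rho_u^{2\lambda}}\sum_{s\in\N_0^u}4^{(\lambda-\alpha)|s|}
 \,=\,C_{\alpha,\lambda}^k\,\rho_u^{-2\lambda}.
\]
Multiply by $\gamma_u^2$, sum over $u$, and use \eqref{eq:error}.
\end{proof}

For Algorithm~\ref{alg:inverse}, we measure frequencies in a way that involves none of $d$, $\alpha$ and $\gamma$.
Let $\mathcal Z$ be the set of non-zero integer sequences with finite support.
We regard $\Z^d\setminus\{0\}$ as a subset of $\mathcal Z$ and put
\[
 R(h)\,:=\prod_{j\in\supp(h)}j\,|h_j|.
\]

\begin{lemma}\label{lem:sums}
For $B\ge3$ and $\lambda>1/2$, we have
\[
 \sum_{\substack{h\in\mathcal Z\\R(h)\le B}}\frac1{R(h)}\,\le\,\exp\big(9(\log B)^{2/3}\big)
 \qquad\text{and}\qquad
 \sum_{\substack{h\in\mathcal Z\\R(h)>B}}\frac1{R(h)^{2\lambda}}\,\le\,Z_\lambda\,B^{1/2-\lambda},
\]
where $Z_\lambda:=\sum_{h\in\mathcal Z}R(h)^{-\lambda-1/2}$ is finite.
\end{lemma}

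\begin{proof}
For $s>0$, the bound $\zeta(1+s)\le1+1/s$ for the Riemann zeta function gives
\[
 \sum_{h\in\mathcal Z}R(h)^{-1-s}\,\le\,\prod_{j=1}^\infty\big(1+2\zeta(1+s)j^{-1-s}\big)
 \,\le\,\exp\big(2(1+1/s)^2\big).
\]
Hence $Z_\lambda$ is finite, and the second estimate follows.
For $s\le1$, the first sum is at most $B^s\exp(8/s^2)$. Take $s=(\log B)^{-1/3}$.
\end{proof}

\begin{remark}\label{rem:weights}
For $1/2<\lambda<\alpha$, define
\begin{equation}\label{eq:Gamma}
 \Gamma_d(\alpha,\gamma,\lambda)\,:=\sup_{h\in\Z^d\setminus\{0\}}\frac{R(h)^\lambda}{r_{d,\alpha,\gamma}(h)}.
\end{equation}
This number is finite for all weights.
Consider product weights with $\gamma_j\le Dj^{-\alpha}$.
If $h$ has $k$ non-zero entries, then $r_{d,\alpha,\gamma}(h)\ge D^{-k}R(h)^\alpha$ and $R(h)\ge k!$.
Therefore
\[
 \Gamma_d(\alpha,\gamma,\lambda)\,\le\,\sup_{k\in\N}D^k(k!)^{\lambda-\alpha}\,<\,\infty,
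\]
and this bound does not depend on $d$.
\end{remark}

\section{Analysis of the Zaremba index}\label{sec:index}

The decimal expansion $1/9^2=0.0123\ldots$ illustrates a general fact:
a number whose ``digits'' in base $b+1$ are the values of a polynomial
is a fraction whose denominator divides a power of $b$.
Multiplication by a power of $b+1$ shifts these digits.
This allows us to write down many nodes of our lattice rule.
We call a polynomial $P$ \emph{integer-valued} if $P(\Z)\subseteq\Z$.

\begin{lemma}\label{lem:digits}
Let $b,t\in\N$ and $y=b+1$. For an integer-valued polynomial $P$ of degree less than $t$, put
\[
 \xi_P(x)\,:=\,\sum_{i=0}^\infty\frac{P(x+i)}{y^{i+1}},\qquad x\in\N_0.
\]
Then $b^t\xi_P(0)\in\Z$, and $\xi_P(x)-y^x\xi_P(0)\in\Z$ for all $x\in\N_0$.
\end{lemma}

\begin{proof}
Splitting off the first term of the series gives
\[
 y\,\xi_P(x)\,=\,P(x)+\xi_P(x+1),
\]
and the second claim follows by induction on $x$.
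Let $\Delta P(x)=P(x+1)-P(x)$, which is again integer-valued.
Taking $x=0$ and subtracting $\xi_P(0)$, we get $b\,\xi_P(0)=P(0)+\xi_{\Delta P}(0)$.
By iteration, $b^t\xi_P(0)$ differs from $\xi_{\Delta^tP}(0)=0$ by an integer.
\end{proof}

The next proposition is the core of the paper.
We give $P$ one run of consecutive zeros for each non-zero entry of $h$.
The length of the run compensates for the size of that entry,
and its parity determines whether $P$ changes sign there.

\begin{prop}\label{prop:core}
Let $b\ge2$ and $1\le t\le m$ be integers, and put $y=b+1$.
Assume that $h\in\Z^d\setminus\{0\}$ satisfies
\begin{equation}\label{eq:relation}
 \sum_{j=1}^dh_j\,y^{(j-1)m}\,\equiv\,0\pmod{b^t}.
\end{equation}
Let $k=|\supp(h)|$, $J=\max\supp(h)$ and $K=(2ekJ)^m$. Then
\[
 \Pi(h)\,>\,\frac{y^t}{(k\,K\,y^2)^k}.
\]
\end{prop}

\begin{proof}
Let $j_1<\cdots<j_k$ be the elements of $\supp(h)$. For $1\le i\le k$, put
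\[
 g_i=h_{j_i},\qquad\omega_i=(j_i-1)m,\qquad W_i=\sum_{l=1}^ig_l\,y^{\omega_l},
\]
and choose $\sigma_i\in\{-1,1\}$ with $\sigma_iW_i\ge0$. Note that $W_1\ne0$.
For each $i$, there are two consecutive non-negative integers $\nu_i$ with
\begin{equation}\label{eq:size}
 kK|g_i|\,\le\,y^{\nu_i}\,<\,kK|g_i|\,y^2 .
\end{equation}
For $i=1$, we take either of them. For $i\ge2$, we take the one with
\begin{equation}\label{eq:parity}
 (-1)^{\nu_i}\,=\,\sigma_{i-1}\sigma_i .
\end{equation}
Let $\nu=\nu_1+\cdots+\nu_k$. By \eqref{eq:size}, we have $y^\nu<(kKy^2)^k\,\Pi(h)$,
so it suffices to prove $\nu\ge t$.

Assume instead that $\nu<t$. In particular, $\nu<m$. The polynomial
\[
 P(x)\,:=\,\prod_{i=1}^k\binom{x-\omega_i}{\nu_i}
\]
is integer-valued and has degree $\nu$. Consider the number
\[
 S\,:=\,\sum_{i=1}^kg_i\,\xi_P(\omega_i).
\]
We reach a contradiction in three steps.

\emph{Step 1: $S$ is an integer.}
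By Lemma~\ref{lem:digits}, $S$ differs from $W_k\,\xi_P(0)$ by an integer.
By \eqref{eq:relation}, $W_k$ is a multiple of $b^t$.
So $W_k\,\xi_P(0)\in\Z$ by the same lemma.

\emph{Step 2: $S\ne0$.}
We have $\xi_P(\omega_i)=y^{\omega_i}\sum_{x\ge\omega_i}P(x)y^{-x-1}$.
With $\omega_{k+1}=\infty$, rearranging these absolutely convergent series gives
\begin{equation}\label{eq:S}
 S\,=\,\sum_{i=1}^k\ \sum_{\omega_i\le x<\omega_{i+1}}\frac{W_i\,P(x)}{y^{x+1}}.
\end{equation}
Let $x$ be an integer. The factor $\binom{x-\omega_l}{\nu_l}$ is non-negative if $x\ge\omega_l$.
If $x<\omega_l$, it is non-zero and has the sign $(-1)^{\nu_l}$.
For $\omega_i\le x<\omega_{i+1}$, the value $P(x)$ is therefore zero or has the sign
\[
 (-1)^{\nu_{i+1}+\cdots+\nu_k}\,=\,\sigma_i\sigma_k,
\]
where we used \eqref{eq:parity}.
So every term in \eqref{eq:S} is zero or has the sign $\sigma_k$.
The term with $i=1$ and $x=\omega_1+m-1$ is not zero,
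because $W_1\ne0$, $\nu_1\le m-1$ and $x<\omega_2$.
Hence $S\ne0$.

\emph{Step 3: $|S|<1$.}
Fix $i$. The polynomial $P$ vanishes at the integers $x$ with $\omega_i\le x<\omega_i+\nu_i$.
Let $x=\omega_i+\nu_i+s$ with $s\in\N_0$. For every $l$, we have
\[
 |x-\omega_l|+\nu_l\,\le\,(J-1)m+\nu_i+s+\nu_l\,\le\,2Jm+s\,=:\,X,
\]
so that $\big|\binom{x-\omega_l}{\nu_l}\big|\le X^{\nu_l}/\nu_l!$.
Since $\nu!/(\nu_1!\cdots\nu_k!)\le k^\nu$ and $\nu<m\le kX$, we get
\[
 |P(x)|\,\le\,\frac{(kX)^\nu}{\nu!}\,\le\,\frac{(kX)^m}{m!}
 \,\le\,\Big(\frac{ekX}{m}\Big)^m
 =\,K\Big(1+\frac{s}{2Jm}\Big)^m\le\,K\,e^{s/2}.
\]
As $y\ge3$, it follows that
\[
 |\xi_P(\omega_i)|\,\le\,\sum_{s=0}^\infty\frac{K\,e^{s/2}}{y^{\nu_i+s+1}}
 \,=\,\frac{K\,y^{-\nu_i}}{y-\sqrt e}\,<\,K\,y^{-\nu_i}\,\le\,\frac1{k\,|g_i|},
\]
where the last inequality is \eqref{eq:size}. Summing over $i$ gives $|S|<1$.

No number has all three properties. Hence $\nu\ge t$.
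\end{proof}

We now insert the parameters of Algorithm~\ref{alg:power}.
They are chosen to balance the two losses $K$ and $y^2$.

\begin{corollary}\label{cor:index}
Let $N\ge2$ be a power of two, and let $m$ and $z$ be as in Algorithm~\ref{alg:power}.
For all $\emptyset\ne u\subseteq\{1,\ldots,d\}$, we have
\[
 \rho_u\,\ge\,N\cdot(5\max u)^{-3m|u|}.
\]
\end{corollary}

\begin{proof}
Write $N=2^\ell$, so that $m\le\ell\le m^2$.
Put $b=2^m$ and $t=\lfloor\ell/m\rfloor$.
Then $1\le t\le m$, the number $b^t$ divides $N$, and $y^t>b^t>2^{-m}N$.
Every dual vector $h$ satisfies \eqref{eq:relation}.
In the notation of Proposition~\ref{prop:core}, the inequalities $y\le3^m$, $k\le J$ and $36e<125$ give
\[
 2^m(kKy^2)^k\,\le\,(2\cdot k\cdot2ekJ\cdot9)^{mk}\,\le\,(5J)^{3mk}.
\]
Hence $\Pi(h)>N(5J)^{-3mk}$.
If $\supp(h)\subseteq u$, then $k\le|u|$ and $J\le\max u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (i) and (iii)]
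Part~(i) is Corollary~\ref{cor:index} for $u=\{1,\ldots,d\}$.

For part~(iii), let $n=2^\ell\ge8$.
All $N\in\mathcal P_n$ lead to the same $m=\lceil\sqrt\ell\,\rceil$, and thus to the same $z\in\Z^d$.
We have $n\le2^{m^2}<a\le3^{m^2}\le3^{4\ell}\le n^7$.
Let $h\ne0$ satisfy $\Pi(h)\le T:=n/(\log(n/2))^{d+1}$.
Then $|h_j|<a$ for all $j$, so that $0<|h\cdot z|<a^d\le n^{7d}$.
The primes in $\mathcal P_n$ exceed $\sqrt n$, and hence at most $14d$ of them divide $h\cdot z$.
By the standard count for hyperbolic crosses, there are $O_d(T(\log n)^{d-1})$ such vectors $h$.
Therefore $\rho(N,z)>T\ge N/(\log N)^{d+1}$ for all but $O_d(n/(\log n)^2)$ primes $N\in\mathcal P_n$.
The claim follows from the prime number theorem.
\end{proof}

\begin{remark}[Other moduli]
The base two plays no special role in Proposition~\ref{prop:core}.
For any $b\ge2$ and $m\in\N$, take $N=b^m$ and $a=(b+1)^m$. If $|u|\le q\le m/2$, then
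\[
 \rho_u\,\ge\,q^{-q}\,(2eqd)^{-qm}\,N^{1-2q/m}.
\]
For fixed $q$ and $m\ge2q/\varepsilon$, all projections of order at most $q$ thus have an index of order
at least $N^{1-\varepsilon}$, with a constant that is polynomial in $1/d$.
\end{remark}

\section{Analysis of the deterministic error}

We begin with Algorithm~\ref{alg:power}.

\begin{theorem}\label{thm:power-detailed}
For every $\alpha>1/2$, there is a computable constant $c_\alpha>0$ such that,
for all $d\in\N$, all weights $\gamma$ and every power of two $N\ge2$,
Algorithm~\ref{alg:power} satisfies
\[
 \edet(Q_N^z)\,\le\,N^{-\alpha}\,\bigg(\sum_{\emptyset\ne u\subseteq\{1,\ldots,d\}}
 \gamma_u^2\,(5\max u)^{c_\alpha m|u|}\bigg)^{1/2}.
\]
\end{theorem}

\begin{proof}
Write $N=2^\ell$ and use Lemma~\ref{lem:index-error} with $\lambda=\alpha-(\alpha-1/2)/\ell$.
Then $N^{-2\lambda}=2^{2\alpha-1}N^{-2\alpha}$.
The function $x\mapsto1-4^{-x}$ is concave and vanishes at zero, and $\ell\le m^2\le5^m$. Hence
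\[
 C_{\alpha,\lambda}\,\le\,A_\alpha\,\ell\,\le\,A_\alpha\,5^m,
 \qquad\text{where}\quad A_\alpha:=\frac{2^{2\alpha+1}}{1-4^{1/2-\alpha}}.
\]
By Corollary~\ref{cor:index},
\[
 C_{\alpha,\lambda}^{|u|}\,\rho_u^{-2\lambda}
 \,\le\,N^{-2\alpha}\cdot2^{2\alpha-1}(A_\alpha5^m)^{|u|}\,(5\max u)^{6\alpha m|u|}.
\]
The claim follows with $c_\alpha=6\alpha+1+\log_5(2^{2\alpha-1}A_\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (ii)]
The sum in Theorem~\ref{thm:power-detailed} is at most $2^d(5d)^{c_\alpha md}$,
and $m^2\le4\log_2N\le6\log N$. This proves the displayed bound.

Now let $\gamma_j\le D\exp(-cj^\beta)$ with $\beta>1$.
For a given set $u$, write $k=|u|$, $J=\max u$ and $Y_u=\sum_{j\in u}j^\beta$.
By the inequality of arithmetic and geometric means,
\[
 c_\alpha mk\log(5J)\,\le\,\frac\varepsilon3\,m^2+\frac{3c_\alpha^2}{4\varepsilon}\,k^2\log^2(5J).
\]
The first term on the right is at most $2\varepsilon\log N$.
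We have $J\le Y_u$ and $k^{1+\beta}\le(1+\beta)Y_u$.
Since $2/(1+\beta)<1$, the second term is at most $cY_u+C'$,
where $C'$ depends only on $\alpha,\beta,c$ and $\varepsilon$.
Theorem~\ref{thm:power-detailed} now yields
\[
 \edet(Q_N^z)^2\,\le\,e^{C'}N^{-2\alpha+2\varepsilon}\prod_{j=1}^\infty\big(1+D^2e^{-cj^\beta}\big),
\]
and the product converges.
\end{proof}

We turn to Algorithm~\ref{alg:inverse} and fix $n$, $\ell$ and $B$ as defined there.
The formula for $w_j(p)$ makes sense for all $j\in\N$.
The following lemma replaces the usual average over generating vectors by an average over primes.
As in the fingerprinting method of Karp and Rabin \cite{KR87},
it rests on the fact that a non-zero integer has few prime factors.

\begin{lemma}\label{lem:collision}
There is an absolute constant $c_0>0$ with the following property.
If $p$ is uniformly distributed on $\mathcal P_n$, then every $h\in\mathcal Z$ with $R(h)\le B$ satisfies
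\[
 \P\big(h\cdot w(p)\equiv_p0\big)\,\le\,\kappa_n\,:=\,c_0\,\ell^5/n.
\]
\end{lemma}

\begin{proof}
Let $u=\supp(h)$, $k=|u|$, and
\[
 F=\prod_{j\in u}(B+j),\qquad G=\sum_{j\in u}h_j\prod_{i\in u\setminus\{j\}}(B+i).
\]
If $p\nmid F$, then $F\cdot(h\cdot w(p))\equiv_pG$ by Fermat's little theorem.
So $h\cdot w(p)\equiv_p0$ implies $p\mid FG$.

With $j_1=\min u$, we have
\[
 G\,\equiv\,h_{j_1}\prod_{i\in u\setminus\{j_1\}}(i-j_1)\pmod{B+j_1}.
\]
The right-hand side is non-zero, and its absolute value is at most $R(h)<B+j_1$. Hence $G\ne0$.

For $j\in u$, both $j$ and $|h_j|$ are at most $B$. Thus $|FG|\le k(2B)^{2k}\le(2B)^{3k}$.
Moreover, $2^{k-1}\le k!\le B$ gives $k\le\log_2(2B)\le\ell^2$.
So $FG$ has at most $\log_2|FG|\le3\ell^4$ prime factors.
Chebyshev's estimate $|\mathcal P_n|\ge c\,n/\log n$, with an absolute constant $c>0$, finishes the proof.
\end{proof}

Put
\[
 V_n:=\exp\big(9(\log B)^{2/3}\big),\qquad T_n:=\frac1{\kappa_nV_n^2},\qquad
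 U(p):=\sum_{\substack{h\in\mathcal Z,\ R(h)\le B\\h\cdot w(p)\equiv_p0}}\frac1{R(h)},
\]
and define the set of good primes by
\[
 \mathcal G_n\,:=\,\{p\in\mathcal P_n\ :\ U(p)\le1/T_n\}.
\]
Lemmas~\ref{lem:sums} and~\ref{lem:collision} give $\E\,U(p)\le\kappa_nV_n$.
Markov's inequality and $B\ge n\ge4$ then yield
\begin{equation}\label{eq:good}
 \P(p\notin\mathcal G_n)\,\le\,\frac1{V_n}\,\le\,\min\Big(\frac1{16},\,e^{-(\log n)^{2/3}}\Big).
\end{equation}
Since $\log B=\ell\log\ell$, we also have
\begin{equation}\label{eq:growth}
 T_n=n^{1-o(1)}\qquad\text{and}\qquad B\ge n^{\log_2\log_2n}.
\end{equation}

\begin{theorem}\label{thm:primes-det}
Let $1/2<\lambda<\alpha$ and $\delta>0$.
For all $d\in\N$, all weights $\gamma$, all $n\ge4$ and all $p\in\mathcal G_n$, we have
\[
 \edet(Q_p^{w(p)})\,\le\,C(\lambda,\delta)\cdot\Gamma_d(\alpha,\gamma,\lambda)\cdot n^{-\lambda+\delta},
\]
with $\Gamma_d$ from \eqref{eq:Gamma} and a constant $C(\lambda,\delta)$ that depends only on $\lambda$ and $\delta$.
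\end{theorem}

\begin{proof}
Write $\Gamma=\Gamma_d(\alpha,\gamma,\lambda)$.
We split the sum in \eqref{eq:error} according to whether $R(h)\le B$.
Since $2\lambda>1$, Lemma~\ref{lem:sums} gives
\[
 \edet(Q_p^{w(p)})^2\,\le\,\Gamma^2\sum_{h\text{ dual}}R(h)^{-2\lambda}
 \,\le\,\Gamma^2\big(U(p)^{2\lambda}+Z_\lambda B^{1/2-\lambda}\big).
\]
By \eqref{eq:growth}, we have $U(p)\le n^{-1+o(1)}$,
and $B^{1/2-\lambda}$ decays faster than any power of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}, part (i)]
The size of $\mathcal G_n$ is given by \eqref{eq:good}.
We may assume $\varepsilon<2\alpha-1$.
Apply Theorem~\ref{thm:primes-det} with $\lambda=\alpha-\varepsilon/2$ and $\delta=\varepsilon/2$,
and bound $\Gamma_d$ by Remark~\ref{rem:weights}.
\end{proof}

\section{Analysis of the randomized error}

With Lemma~\ref{lem:collision} at hand, we can follow the strategy of \cite{KKNU19} and \cite{GK25}.
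A good prime has no small dual vectors, each frequency of moderate size is dual for only few primes,
and the median suppresses the primes that are not good.

\begin{theorem}\label{thm:primes-ran}
Let $1/2<\lambda<\alpha$ and $\delta>0$.
For all $d\in\N$, all weights $\gamma$ and all $n\ge4$, Algorithm~\ref{alg:inverse} satisfies
\[
 \eran(M_n)\,\le\,C(\lambda,\delta)\cdot\Gamma_d(\alpha,\gamma,\lambda)\cdot n^{-\lambda-1/2+\delta},
\]
with $\Gamma_d$ from \eqref{eq:Gamma} and a constant $C(\lambda,\delta)$ that depends only on $\lambda$ and $\delta$.
\end{theorem}

\begin{proof}
Let $\|f\|_{d,\alpha,\gamma}\le1$ and $\Gamma=\Gamma_d(\alpha,\gamma,\lambda)$.
For every set $A\subseteq\Z^d\setminus\{0\}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
 \sum_{h\in A}|\hat f(h)|\,\le\,\Gamma\,\Big(\sum_{h\in A}R(h)^{-2\lambda}\Big)^{1/2}.
\end{equation}
Let $p$ be uniformly distributed on $\mathcal P_n$, and put
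\[
 Y(p)\,:=\sum_{\substack{h\in\Z^d\setminus\{0\},\ h\cdot w(p)\equiv_p0\\T_n\le R(h)\le B}}|\hat f(h)|.
\]
If $p\in\mathcal G_n$, then every dual vector with $R(h)\le B$ satisfies $R(h)\ge T_n$.
In this case, \eqref{eq:error}, \eqref{eq:CS} and Lemma~\ref{lem:sums} imply
\[
 |I_d(f)-Q_p^{w(p)}(f)|\,\le\,Y(p)+\Gamma\,\big(Z_\lambda B^{1/2-\lambda}\big)^{1/2}.
\]
For $R(h)\ge T_n$, we have $R(h)^{-2\lambda}\le T_n^{1-2\lambda}/R(h)$.
So Lemma~\ref{lem:collision}, \eqref{eq:CS} and Lemma~\ref{lem:sums} yield
\[
 \E\,Y(p)\,\le\,\kappa_n\,\Gamma\,\big(T_n^{1-2\lambda}V_n\big)^{1/2}\,\le\,\Gamma\,T_n^{-\lambda-1/2}.
\]
We combine Markov's inequality for $Y(p)$ with \eqref{eq:good}.
With probability at least $7/8$, this gives
\begin{equation}\label{eq:single}
 |I_d(f)-Q_p^{w(p)}(f)|\,\le\,\eta\,:=\,16\,\Gamma\,T_n^{-\lambda-1/2}
 +\Gamma\,\big(Z_\lambda B^{1/2-\lambda}\big)^{1/2}.
\end{equation}

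The probability that \eqref{eq:single} fails for at least half of the primes $p_1,\ldots,p_L$
is at most $2^L\,8^{-L/2}=2^{-L/2}\le1/B$.
Outside this event, the real and the imaginary part of $I_d(f)-M_n(f)$ both lie in $[-\eta,\eta]$.
On the event, they are still bounded by $\Gamma Z_\lambda^{1/2}$ in absolute value,
because this bounds the error of every lattice rule by \eqref{eq:error} and \eqref{eq:CS}.
Altogether,
\[
 \E\,|I_d(f)-M_n(f)|\,\le\,\sqrt2\,\eta+\sqrt2\,\Gamma\,Z_\lambda^{1/2}/B,
\]
and the claim follows from \eqref{eq:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}, part (ii)]
We may again assume $\varepsilon<2\alpha-1$.
Take $\lambda=\alpha-\varepsilon/2$ and $\delta=\varepsilon/2$ in Theorem~\ref{thm:primes-ran},
and use Remark~\ref{rem:weights}.
\end{proof}

\end{document}
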